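# The critical planar random-bond Ising model has the strong box-crossing property at every disorder strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Ising model on $\mathbb Z^2$ with i.i.d. couplings in an arbitrary compact subinterval of $(0,\infty)$. At the critical temperature, the quenched FK measure satisfies the strong box-crossing property with probability tending to one. No smallness or self-duality of the disorder is assumed. The main tool is a deterministic bound on the gradient of the effective coupling of a planar Ising network, independent of its size.

## 1. Introduction

Give each edge $e$ of $\mathbb Z^2$ a coupling $K_e>0$. Write $\phi_G^0$ and $\phi_G^1$ for the free and wired FK–Ising measures on $G$, with edge parameters $1-e^{-2K_e}$. Let $\Lambda_n=[-n,n]^2$ and $A_n=\Lambda_n\setminus\Lambda_{n/2}$. For $n\ge100$, put
$$X_n=\min\{\phi^0_{A_n}(\text{an open circuit surrounds the hole}),\ \phi^1_{A_n}(\text{a dual circuit surrounds the hole})\}.$$
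A uniform lower bound on $X_n$ is called the *strong box-crossing property*. We write $\mathbf P,\mathbf E$ for probability and expectation over the couplings.

### Previous results

- For constant critical couplings, the property is due to Duminil-Copin, Hongler and Nolin [DHN].
- Mahfouf [M, Theorem 1.5] takes $e^{-2K_e}=\tan(\theta_e/2)$, where $\theta_e=\pi/4+t\mathcal N_e$ and the $\mathcal N_e$ are independent standard Gaussians. He proves the circuit bound with probability $1-O(n^{-4})$ for $t\le cn^{-1/3}(\log n)^{-1/6}$, and convergence to $\mathrm{SLE}_{16/3}$ for slightly smaller $t$. Avérous and Mahfouf [AM] treat cluster weights $1<q\le4$, also with vanishing disorder.
- The strongest results I know of are in OpenAI's preprints of October 2026. They prove quenched convergence to SLE for disorder that is fixed but **sufficiently small**: for FK interfaces with two-valued bonds [O1], and for spin interfaces with two-valued [O2] or general bounded bonds [O3].
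- For disorder of arbitrary strength, the results I know of are qualitative: continuity of the energy density [AW], and vanishing magnetization at self-dual points [CS].

Open Question 1 of [M] asks for the strong box-crossing property, with high probability, for an arbitrary two-valued law. An annealed approach is mentioned there without proof.

### New results

Let the $J_e$ be i.i.d. and non-constant, with values in $[J_-,J_+]\subset(0,\infty)$, and set $K_e=\beta J_e$. Let $\beta_0$ be the critical point $\beta_c=\inf\{\beta:\mathbf E\langle\sigma_0\rangle^+>0\}$. The results also hold if $\beta_0$ is defined as a self-dual point, meaning that $\log\sinh 2K_e$ has a symmetric law.

**Theorem 1.** There are $c,C>0$, depending only on $J_+/J_-$, such that:

(a) For every $M\ge0$,
$$\lim_{n\to\infty}\ \sup_{|\beta-\beta_0|\le M/n}\mathbf P(X_n<c)=0.$$

(b) At $\beta_0$, for all $n\ge100$ and $x>0$,
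$$\mathbf P(X_n<x)\le Cx^c,\qquad \mathbf E\langle\sigma_0\rangle^+_{\Lambda_n}\le Cn^{-c}.$$

This removes the smallness assumption from the crossing estimate and answers Open Question 1 of [M]. The constant $c$ in (a) does not depend on $M$. That is false without disorder [DGP], and it shows that disorder makes the critical window wider than $1/n$, in agreement with the logarithmic corrections predicted in [DD].

For Mahfouf's model we obtain the optimal range of $t$.

**Theorem 2.** There are absolute $c,C>0$ such that, for all $t>0$ and $n\ge100$, with probability at least $1-Cn^2e^{-c/t^2}$ all angles in $\Lambda_n$ lie in $(0,\pi/2)$ and $X_n\ge c$.

Thus [M, Theorem 1.5] holds for $t\le c'/\sqrt{\log n}$. This order is optimal: for $t\ge C'/\sqrt{\log n}$, some angle leaves $(0,\pi/2)$ with high probability.

I do not prove convergence to SLE at strong disorder, and I do not treat couplings that can vanish.

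Both theorems rest on a deterministic inequality. A *network* is a finite connected graph $G$ with couplings and two disjoint nonempty vertex sets $A,B$, its *terminals*. Let $Z_{+\pm}$ be the Ising partition function with spins $+$ on $A$ and $\pm$ on $B$. Define
$$\Gamma=\Gamma_G(A,B)=\tfrac12\log\frac{Z_{++}}{Z_{+-}},\qquad m=\tanh\Gamma,\qquad h=\log\sinh2\Gamma,\qquad h_e=\log\sinh2K_e.$$
The network is *planar* if contracting each terminal to a point and adding an edge $AB$ gives a planar graph.

**Theorem 3.** Every planar network satisfies
$$\sum_e\Big(\frac{\partial h}{\partial h_e}\Big)^2\le125\,(1+|h|).$$

Section 3 proves this inequality. Section 4 deduces Theorems 1(b) and 2. Sections 5 and 6 prove Theorem 1(a).

## 2. Effective couplings

We use the standard FKG, monotonicity, Markov and duality properties of FK measures [G], and Harris's inequality for $\mathbf P$. We also use the following two theorems.

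**Ding–Song–Sun [DSS, Theorem 1.1].** In a finite ferromagnetic Ising model with arbitrary real external fields, the difference between the expectations of a spin under $+$ and $-$ conditions on a vertex set is at most its value in zero field.

**Köhler-Schindler–Tassion [KT, Theorem 1].** Let $\mathcal C(a,b)$ be the event that $[-a,a]\times[-b,b]$ is crossed horizontally. For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ such that
$$P(\mathcal C(\rho n,n))\ge\psi_\rho\big(P(\mathcal C(n,\rho n))\big)$$
for every $n\ge1$ and every positively associated bond percolation $P$ invariant under the symmetries of $\mathbb Z^2$.

Outside the proof of Theorem 3, all couplings lie in a fixed compact interval $\mathcal I\subset(0,\infty)$, invariant under the duality $h_e\mapsto-h_e$. Constants depend only on $\mathcal I$ unless stated otherwise. Stars denote dual objects, and every statement has a dual version.

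We recall four elementary facts.

- The number $m$ is the probability of $A\leftrightarrow B$ when the terminals are wired separately. The number $e^{-2\Gamma}=(1-m)/(1+m)$ is the probability of no open connection when they are wired together.
- $\Gamma$ increases with the couplings, the graph and the terminals.
- For networks in series, the values of $m$ multiply.
- For a planar network and its dual, $m=e^{-2\Gamma^*}$. Equivalently, $h^*=-h$.

**Lemma 4.** For disjoint $A,B_1,B_2$,
$$\Gamma_G(A,B_1\cup B_2)\le\Gamma_{G\setminus B_2}(A,B_1)+\Gamma_{G\setminus B_1}(A,B_2).$$

*Proof.* Contract $A$. Let $\tanh\lambda_{s_1s_2}$ be the mean of its spin when $B_i$ has spin $s_i$. Apply [DSS] in $G\setminus B_2$, with the fields induced by plus spins on $B_2$ and an extra field $-(\lambda_{++}+\lambda_{-+})/2$ at $A$. This gives
$$\lambda_{++}-\lambda_{-+}\le2\Gamma_{G\setminus B_2}(A,B_1).$$
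Similarly, $\lambda_{-+}-\lambda_{--}\le2\Gamma_{G\setminus B_1}(A,B_2)$. Add the two bounds and use $\lambda_{++}=-\lambda_{--}=\Gamma_G(A,B_1\cup B_2)$. ∎

A related likelihood-ratio bound appears in [O4].

If $\Gamma\le\sum_i\Gamma_i$ for networks on the same lattice with independent couplings, then subadditivity of $\tanh$ and Harris's inequality give
$$\mathbf E\tanh\Gamma\le\sum_i\mathbf E\tanh\Gamma_i,\qquad \mathbf Ee^{-2\Gamma}\ge\prod_i\mathbf Ee^{-2\Gamma_i}.\tag{1}$$

Let $\Gamma_x(\ell)$ be the effective coupling between $x+\Lambda_\ell$ and $x+\partial\Lambda_{2\ell}$. Let $N_x(\ell)$ be the event that no open path joins these sets. Define $\Gamma_x^*(\ell)$ and $N_x^*(\ell)$ on the dual lattice, with centre $x+(\frac12,\frac12)$. All four depend only on edges of $x+\Lambda_{2\ell}$. Whatever the configuration outside this box,
$$\phi(N_x(\ell))\ge e^{-2\Gamma_x(\ell)},\qquad\phi(N^*_x(\ell))\ge e^{-2\Gamma^*_x(\ell)}.\tag{2}$$
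For i.i.d. couplings, put $u(\ell)=\mathbf Ee^{-2\Gamma_0(\ell)}$ and $u^*(\ell)=\mathbf Ee^{-2\Gamma_0^*(\ell)}$.

Lemma 4 and monotonicity have three consequences.

**Covering.** Suppose $G\subset\mathbb Z^2$, $\operatorname{dist}_\infty(A,B)\ge2\ell$, and $A$ is covered by boxes $x_i+\Lambda_\ell$ with $x_i\in A$. Then
$$\Gamma_G(A,B)\le\sum_i\Gamma_{x_i}(\ell).\tag{3}$$
In particular, $u(n)\ge u(\ell)^{C(n/\ell)^2}$ for $n\ge2\ell$.

**Annuli and rectangles.** Split $\partial\Lambda_{2\ell}$ into its four sides. Then
$$\Gamma_0(\ell)\le\sum_{i=1}^4\Gamma(R^i),\tag{4}$$
where the $R^i$ are the rotations of $[-2\ell,2\ell]\times[\ell,2\ell]$, with the long sides as terminals.

Let $m_\ell$ be the value of $m$ between the short sides of $[0,4\ell+1]\times[0,\ell-1]$. By duality, $e^{-2\Gamma(R^i)}$ is a copy of its dual-lattice analogue $m_\ell^*$. Cover the middle contour of $A_n$ by boxes of radius $\ell=\lfloor n/20\rfloor$. Then FKG, (2) and (4) give
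$$X_n\ge\text{a product of boundedly many congruent copies of }m_\ell\text{ and }m_\ell^*.\tag{5}$$

**Gluing.** Let $A,B$ be boundary arcs of a rectangle, and let $x$ be a boundary vertex between them. Let $A^+,B^+$ be these arcs extended to $x$. Then
$$m(A,B)\ge m(A,B^+)\,m(A^+,B).\tag{6}$$
Indeed, split the corresponding dual terminal at $x$ and apply Lemma 4. Deleting either half is dual to wiring the corresponding primal arc.

## 3. The gradient inequality

We use Kadanoff–Ceva fermions and Chelkak's s-embeddings [Ch]. Related embeddings with a quadrilateral boundary appear in [KLRR]. The idea is that the derivatives $\partial h/\partial h_e$ are proportional to the radii of disjoint discs.

### Proof of Theorem 3

By duality, assume $h\ge0$. Contract the terminals. Delete all edges lying on no self-avoiding path from $A$ to $B$, since they do not affect $\Gamma$. Each remaining edge can be pivotal for $A\leftrightarrow B$, so $\partial\Gamma/\partial K_e>0$.

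The graph $G+AB$ is now 2-connected. Joining each vertex to its incident faces divides the sphere into quadrilaterals, one per edge. Those belonging to edges of $G$ form a closed disc $\mathbb D$ with boundary $A,f_0,B,f_0'$. Orient $\mathbb D$ so that this order is counterclockwise.

**Step 1: fermions.** For a face $f$, choose $\gamma\subset E(G)$ whose dual edges form a chain with mod-2 boundary $f_0+f$. For a vertex $v$ incident to $f$, set
$$Y(v,f)=\cosh\Gamma\,\Big\langle\sigma_v\exp\Big(-2\sum_{xy\in\gamma}K_{xy}\sigma_x\sigma_y\Big)\,(\sigma_A+\sigma_B,\ \sigma_A-\sigma_B)\Big\rangle_G\in\mathbb R^2.$$
Two choices of $\gamma$ differ by the edge boundary of a set containing neither $A$ nor $B$. Flipping the spins in this set shows that $Y(v,f)$ is well defined up to a sign, which does not depend on the couplings.

Consider an edge $e$ with coupling $K$. Choose chains for its two faces that differ exactly by $e$, and call $f$ the face whose chain omits $e$. Label the quadrilateral $v,f,v',f'$ counterclockwise. The identity $e^{-2K\sigma_v\sigma_{v'}}=\cosh2K-\sigma_v\sigma_{v'}\sinh2K$ shows that the values of $Y$ on the sides $vf,\ fv',\ v'f',\ f'v$ have the form
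$$y_1=e^Ka+e^{-K}b,\quad y_2=e^Ka-e^{-K}b,\quad y_3=e^{-K}a-e^Kb,\quad y_4=e^{-K}a+e^Kb,\tag{7}$$
for some $a=a_e$ and $b=b_e$ in $\mathbb R^2$.

On $\partial\mathbb D$, formula (7) holds with $K=\Gamma$, $a=(1,0)$ and $b=(0,1)$. To check this, use the empty chain for $f_0$. For $f_0'$, use all edges at $B$ and flip $\sigma_B$.

**Step 2: derivatives.** Let tildes refer to a second set of couplings. On each side, oriented from the face to the vertex, put the product of the first component of $Y$ and the second component of $\tilde Y$. By (7), the counterclockwise circulation of this 1-form around a quadrilateral is
$$-4\sinh(K-\tilde K)\,(a_1\tilde b_2-\tilde a_2b_1).$$
These circulations sum to the circulation around $\partial\mathbb D$. Change only $K_e$ and let the change tend to zero. We obtain $\partial\Gamma/\partial K_e=\det(a_e,b_e)$. Hence
$$\frac{\partial h}{\partial h_e}=\frac{r_e}{r_0},\qquad r_e:=2\tanh(2K_e)\det(a_e,b_e)>0,\qquad r_0:=2\tanh2\Gamma\in[\sqrt2,2].\tag{8}$$

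**Step 3: embeddings.** Write $x\odot y=(xy^T+yx^T)/2$. By (7), there is a symmetric-matrix-valued function $H$ on vertices and faces with
$$H(v)-H(f)=Y(v,f)\odot Y(v,f).$$
Add a centre $z=z_e$ to each quadrilateral. Define $H(z)$ by the following formulas, which are consistent by (7):
$$H(v)-H(z)=\frac{y_4\odot y_1}{\cosh2K},\qquad H(f)-H(z)=-\tanh(2K)\,y_1\odot y_2,$$
$$H(v')-H(z)=\frac{y_2\odot y_3}{\cosh2K},\qquad H(f')-H(z)=\tanh(2K)\,y_3\odot y_4.$$
Extend $H$ affinely to the four triangles around $z$. For $j\in\mathbb Z$, define
$$S_j=2^{-j}H_{11}-2^jH_{22}+2iH_{12}:\mathbb D\to\mathbb C.$$
Identify $x\in\mathbb R^2$ with $2^{-j/2}x_1+i2^{j/2}x_2$. The linear map $H\mapsto S_j$ then sends $x\odot y$ to the complex product $xy$, and the identification preserves determinants.

By (7), $\det(y_3,y_1)=\det(y_2,y_4)=2\cosh(2K)\det(a,b)$. It follows that the image of the $k$-th triangle has base $|y_k|^2$ and signed area $r_e|y_k|^2/2>0$. Each quadrilateral is therefore mapped to a simple, positively oriented polygon containing the open disc of radius $r_e$ about $S_j(z_e)$. The same computation shows that $S_j(\partial\mathbb D)$ is a simple polygon.

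The map $S_j$ is open in the interior of $\mathbb D$, and the number of preimages of a generic point is the winding number of $S_j(\partial\mathbb D)$. So $S_j$ is a homeomorphism onto its image. In particular, for each $j$ these discs are disjoint.

**Step 4: locating the centres.** Fix the additive constant so that, with $\lambda=e^{2\Gamma}$,
$$H(A)=-H(B)=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad H(f_0)=-\operatorname{diag}(\lambda,\lambda^{-1}),\quad H(f_0')=-\operatorname{diag}(\lambda^{-1},\lambda).$$
Then $S_0(\mathbb D)$ is the rhombus with vertices $\pm2i$ and $\pm2e^h$. Thus $r_e\le2$, and throughout $\mathbb D$,
$$|H_{12}|\le1,\qquad |H_{11}-H_{22}|\le2e^h(1-|H_{12}|)\le\lambda(1-|H_{12}|).\tag{9}$$

On the $k$-th triangle, every increment of $H$ has the form $y_k\odot y$, so $|d\operatorname{tr}H|\le|dS_0|$. Since the rhombus is convex, $\operatorname{tr}H$ is a 1-Lipschitz function of $S_0$. Equivalently,
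$$\det(H(p)-H(p'))\le0\qquad(p,p'\in\mathbb D).$$
Taking $p'=A$ and $p'=B$ gives $H_{11}H_{22}\le1$.

We also have $H_{11}H_{22}\ge0$. Indeed, if $H_{11}<0<H_{22}$, then (9) gives $H_{11}+\lambda>\lambda|H_{12}|$. This would imply
$$\det(H-H(f_0))>|H_{12}|-H_{12}^2\ge0,$$
a contradiction. The opposite signs are excluded using $f_0'$.

Now assign an integer $j$ to each edge $e$, using the entries of $H(z_e)$. Take $j=\lfloor\log_2|H_{11}|\rfloor$ if $|H_{11}|>1$, take $j=-\lfloor\log_2|H_{22}|\rfloor$ if $|H_{22}|>1$, and take $j=0$ otherwise. The bounds above give $|S_j(z_e)|\le5$ and $|j|\le\log_2(1+2e^h)\le2h+2$.

For each $j$, the discs of the edges assigned to $j$ are disjoint and lie in a disc of radius 7. Hence $\sum_er_e^2\le49(4h+5)$, and (8) completes the proof. ∎

### Concentration

Write $\partial_e=\partial/\partial K_e$ and $d_eF=\sup_{K_e\in\mathcal I}|\partial_eF|$.

By the high-temperature expansion, $m$ is a ratio of two affine functions of $\tanh K_e$ with nonnegative coefficients. As $K_e$ varies in $\mathcal I$, both $m$ and $\partial_em$ therefore change by bounded factors. Also $\Gamma$ changes by a bounded amount, and so does $h=\log(2m\cosh^2\Gamma)$. For any network, it follows that
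$$|\partial_eF|\ge c\,d_eF\qquad\text{for }F=m\text{ and }F=e^{-2\Gamma}.\tag{10}$$
Put $g=\operatorname{sgn}(h)(\sqrt{1+|h|}-1)$. Since $dm/dh\asymp e^{-|h|}$, Theorem 3 gives, for planar networks,
$$\sum_e(d_em)^2\le C,\qquad\sum_e(d_eg)^2\le C.\tag{11}$$

If the squared coordinate oscillations of a function of independent variables sum to at most $v$ everywhere, the function deviates from its mean by more than $y$ with probability at most $2e^{-y^2/(2v)}$ [BLM, Theorem 6.7]. Apply this to $g$. For a planar network with independent couplings,
$$\mathbf Ee^{-2\Gamma}\ge\delta\quad\Longrightarrow\quad\mathbf Eg\le C_\delta\ \text{ and }\ \mathbf P(\Gamma>y)\le C_\delta e^{-cy}\quad(y>0).\tag{12}$$
Indeed, the hypothesis makes $g$ bounded above with probability at least $\delta/2$, which bounds its mean. The tail estimate follows because $g\asymp\sqrt\Gamma$ for large $\Gamma$.

## 4. Crossing estimates with polynomial tails

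From now on the couplings are i.i.d.

**Lemma 5.** There is an absolute $\varepsilon_0>0$ such that $u(\ell),u^*(\ell)\le1-\varepsilon_0$ for all $\ell$, both at $\beta_c$ and for every self-dual law.

*Proof.* By (2) and independence, the averaged probability that $N_x(\ell)$ fails in $k$ given disjoint boxes is at most $(1-u(\ell))^k$. If $u(\ell)>1-\varepsilon_0$, counting paths in $\ell\mathbb Z^2$ shows that long open paths have exponentially small averaged probability. The magnetization then vanishes.

If $u^*(\ell)>1-\varepsilon_0$, the same holds for dual paths. Only finitely many dual circuits then surround the origin, so there is an infinite open cluster and the magnetization is positive.

Each condition is open in $\beta$, so neither holds at $\beta_c$. The two conditions are incompatible, so neither holds when $u=u^*$. ∎

Let $R_n=[-10n,10n]\times[0,n]$, and let $\partial^+R_n$ be the union of its left, top and right sides. For $k\le n$, let $I_k=[-k,k]\times\{0\}$ and
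$$a(k,n)=\mathbf E\,m_{R_n}(I_k,\partial^+R_n).$$
This quantity decreases in $n$.

**Lemma 6.** For every $\delta>0$ there are $c_\delta>0$ and a power of two $T_\delta$ with the following property. If $n\ge8$ is a power of two, $k\le n/4$, and
$$a(k,n)\ge\delta,\qquad a(k,n/4)\le1-\delta,$$
then $u^*(T_\delta n)\ge c_\delta$.

*Proof.* Constants in this proof may depend on $\delta$. Write $R=R_n$ and $I=I_k$. By Lemma 4 and symmetry, $\mathbf Em_R(I,B)\ge\delta/4$, where $B$ is either the right side or the right half of the top side.

In the first case, monotonicity gives $\mathbf Em_{2n}\ge\delta/4$. The dual of (4) then gives $u^*(2n)\ge(\delta/4)^4$, and (3) transfers this bound to any fixed larger dyadic multiple of $n$. We therefore assume the second case.

**Removing the wiring.** Let $I'=I+(0,n)$. Apply (6) with $x$ the midpoint of the right side. Symmetry and Harris's inequality give $\mathbf Em_R(I,I')\ge\delta^2/16$.

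Let $\Gamma_1=\Gamma_{R_{n/4}}(I,\partial^+R_{n/4})$, and let $\Gamma_2$ be its mirror image at $I'$. Let $\mathcal V$ be the event of a vertical crossing of $[-10n,10n]\times[3n/8,5n/8]$. We claim that
$$\phi_R^0(\mathcal V)\ge m_R(I,I')\,e^{-2\Gamma_1-2\Gamma_2}.\tag{13}$$
Wire $I$ and $I'$ separately. Then $\mathcal V$ has probability at least $m_R(I,I')$. Given the configuration outside $R_{n/4}$, the cluster of $I$ avoids $\partial^+R_{n/4}$ with probability at least $e^{-2\Gamma_1}$. The same holds at $I'$. Given two clusters confined in this way, the remaining configuration has the free measure on a subgraph of $R$, which is dominated by $\phi_R^0$. This proves (13).

We have $m_R(I,I')\ge\delta^2/32$ with probability at least $\delta^2/32$. By the second hypothesis and (12), $\mathbf P(\Gamma_i>C)\le\delta^2/128$ for a suitable $C$. So (13) gives, after translation and rotation,
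$$\mathbf E\phi^0_{\Lambda_{10n}}(\mathcal C(n/8,10n))\ge b,\tag{14}$$
for some $b=b(\delta)>0$.

**Crossing in the long direction.** Take $N\ge20n$, and mark each vertex independently with probability $\lambda/N^2$. For each marked $x$, delete all edges leaving $x+\Lambda_N$. Almost surely all components are finite. Sample the free FK measure on each component, and let $P$ be the resulting law averaged over marks and couplings.

The law $P$ is invariant under lattice symmetries. It is positively associated by FKG and Harris, because conditional probabilities of increasing events increase with the couplings and decrease with the marks.

Put $b'=\psi_{80}(b/2)$. Choose $\lambda$ with $e^{-\lambda}\le b'/2$. An edge of $\Lambda_{10n}$ is deleted with probability at most $C\lambda n/N$. Fix $N/n$ so that this is at most $1/2$. Then (14) and [KT] give $P(\mathcal C(10n,n/8))\ge b'$.

With probability at least $1-e^{-\lambda}$, there is a mark in $\Lambda_{N/2}$. On this event, the configuration in $\Lambda_{N/2}$ is dominated by $\phi^0_{\Lambda_{2N}}$. Hence
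$$\mathbf E\phi^0_{\Lambda_{2N}}(\mathcal C(10n,n/8))\ge b'/2.$$
Choose $T_\delta\ge16N/n$. A bounded number of translates and rotations of this crossing force a circuit along $\partial\Lambda_{3T_\delta n/2}$. Their boxes of radius $2N$ lie strictly between radii $T_\delta n$ and $2T_\delta n$. By duality, $e^{-2\Gamma_0^*(T_\delta n)}$ is the probability of an open circuit in that annulus with free boundary conditions. FKG and Harris now give $u^*(T_\delta n)\ge c_\delta$. ∎

**Proposition 7.** For each $\varepsilon>0$ there are $c,C>0$ such that, if $u(\ell),u^*(\ell)\le1-\varepsilon$ for all $\ell\le CL$, then $u(\ell),u^*(\ell)\ge c$ for all $\ell\le L$.

*Proof.* The induction on good scales is inspired by Tassion [T]. Until the last paragraph, all scales are powers of two.

In (4), cover one terminal of each rectangle by $2n/k$ translates of $I_k$. Lemma 4 and $1-e^{-2\Gamma}\le2\tanh\Gamma$ give
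$$a(k,n)\ge\frac{\varepsilon k}{16n}\tag{15}$$
at every scale $n$ covered by the hypothesis.

Put $\delta=\min(\varepsilon/64,4^{-32})$. Choose $0<c_1\le c_\delta$ so that $u(1)\ge c_1$ for all laws on $\mathcal I$. Put $\delta'=\min(c_1,\varepsilon/128)$.

**(i) If $u(n)\ge c_1$, then $u^*(8T_{\delta'}n)\ge c_{\delta'}$.** By (3), $a(n,2n)\le1-c_1$. By (15), $a(n,8n)\ge\varepsilon/128$. So Lemma 6 applies.

**(ii) There is a constant power of two $D\ge4$ such that $u(n)\ge c_1$ implies $\min\{a(n,Dn),a^*(n,Dn)\}\le1/2$.** Suppose $a(n,Dn)>1/2$. For every dyadic $r\in[8n,Dn]$, we have $a(n,r)>1/2$ and $a(n,r/4)\le1-c_1$. Lemma 6 gives $u^*(T_{\delta'}r)\ge c_{\delta'}$. Wire the boundaries of the dyadic dual annuli between radii $n$ and $Dn$. The series law and independence yield
$$a^*(n,Dn)\le(1-c_{\delta'})^{\log_2D-C}.$$
This is at most $1/2$ for large $D$.

**(iii) If $a(n,Dn)\le1/2$, then $u^*(n')\ge c_1$ for some dyadic $n'\in[2n,Cn]$.** Start from $(k_0,n_0)=(n,Dn)$, and set
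$$n_{j+1}=16n_j,\qquad k_{j+1}=\min(32k_j,4n_j).$$
Suppose $a(k_j,n_j)\le1/2$. Cover $I_{k_{j+1}}$ by at most 32 translates of $I_{k_j}$. The corresponding translates of $R_{n_j}$ lie in $R_{4n_j}$. By Lemma 4 and (1),
$$a(k_{j+1},n_{j+1}/4)\le1-4^{-32}.$$
If $a(k_{j+1},n_{j+1})\ge\delta$, Lemma 6 proves (iii). Otherwise $a(k_{j+1},n_{j+1})\le1/2$, and we continue. The ratio $k_j/n_j$ doubles until it equals $1/4$, at which point (15) forces the procedure to stop. There are at most $\log_2D$ steps.

Starting at scale 1, apply (ii), (iii) and their duals repeatedly. This produces scales with successive ratios in $[2,C]$ at which $\max(u,u^*)\ge c_1$. At each of them, (i) or its dual bounds the other quantity at a comparable scale. Covering, (3), fills in all remaining scales above a constant. Bounded scales are handled by compactness of $\mathcal I$. Reaching scale $L$ uses the hypothesis only up to a constant multiple of $L$. ∎

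**Proof of Theorem 1(b).** Comparison with constant couplings shows that $\mathcal I$ can be chosen depending only on $J_+/J_-$. Lemma 5 and Proposition 7 give $u,u^*\ge c$ at all scales. By (3), the rectangles in (4) satisfy $\mathbf Ee^{-2\Gamma}\ge c$. They therefore have the tails in (12), and
$$\mathbf P\big(\Gamma_x(\ell)+\Gamma_x^*(\ell)>y\big)\le Ce^{-cy}.\tag{16}$$
The same tails and (5) give the bound on $X_n$. Finally, the series law and independence give
$$\mathbf E\langle\sigma_0\rangle^+_{\Lambda_{2^k}}\le\prod_{j<k}(1-u(2^j))\le(1-c)^k.\qquad∎$$

**Proof of Theorem 2.** Clip each $t\mathcal N_e$ to $[-\pi/8,\pi/8]$. This changes an angle in $\Lambda_n$ with probability at most $Cn^2e^{-c/t^2}$.

The clipped law is self-dual and supported in a fixed interval. As in the preceding proof, the rectangles in (4) and their dual analogues satisfy $\mathbf Eg\le C$, uniformly in $t$. By (11), $g$ is a $Ct$-Lipschitz function of $(\mathcal N_e)$. Gaussian concentration gives $\mathbf P(g>C+1)\le e^{-c/t^2}$. Apply (5). ∎

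## 5. The critical window is wider than $1/n$

Let $\nu$ be a non-degenerate law on $\mathcal I$ satisfying the conclusion of Lemma 5. Let $\chi$ be bounded and strictly increasing, with $\int\chi\,d\nu=0$. For small $t$, put $\nu_t=(1+t\chi)\nu$. A subscript $t$ refers to couplings with this law.

**Proposition 8.** There is $\varepsilon_1>0$, depending only on $\mathcal I$, such that for every $M>0$ and all sufficiently large $\ell$,
$$u^*_{M/\ell}(\ell)\le1-\varepsilon_1.$$

The proof adapts the fluctuation argument of Aizenman and Wehr [AW] to crossing probabilities. The comparison of influences with covariances is inspired by [DM]. Primed constants may depend on $\nu,\chi,M$. Unprimed constants may not.

*Proof.* Let $\mathbf E_{S,t}$ integrate the couplings in a finite edge set $S$ against $\nu_t$. Cauchy–Schwarz, applied to the product density, gives
$$\mathbf E|\mathbf E_{S,t}V|\le e^{C't^2|S|}\|V\|_2.\tag{17}$$
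Put $\nabla_eF=\int\chi(K_e)F\,\nu(dK_e)$. Then
$$\frac d{dt}\mathbf E_{S,t}F=\mathbf E_{S,t}\sum_{e\in S}\nabla_eF.$$
If $F$ is increasing and satisfies (10), non-degeneracy of $\nu$ implies
$$c'\partial_eF\le\nabla_eF\le C'\partial_eF.\tag{18}$$

**Step 1: four inequalities.** Let $\phi$ be the FK measure on a large square, with the left and right sides wired separately. Let $\mathcal H$ be the horizontal crossing event, and put $F=\phi(\mathcal H)$. For edge sets $S$ well inside the square, define
$$\Delta^+(S)=\phi(\mathcal H\mid S\text{ open})-F,\qquad\Delta^-(S)=F-\phi(\mathcal H\mid S\text{ closed}),\qquad\Delta=\Delta^++\Delta^-,$$
$$W_e=\nabla_eF,\qquad\mathcal R(S,t)=\int_0^t\mathbf E_{S,\tau}\sum_{e\in S}W_e\,d\tau.$$
We identify boxes with their edge sets. For $\ell\ge2$, let $k=\lfloor\ell/2\rfloor$. Fix a set $Z_\ell\subset\Lambda_{2\ell}$ of bounded cardinality such that the squares $x+\Lambda_k$, $x\in Z_\ell$, cover $\Lambda_{2\ell}$. Put
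$$\kappa_\ell=\prod_{x\in Z_\ell}e^{-2\Gamma_x(k)-2\Gamma_x^*(k)}.$$

The functions $\Delta^\pm(S)$ are nonnegative and increasing in $S$. The function $\Delta(S)$ does not depend on the couplings in $S$. We claim that, for $t\ge0$,
$$\mathcal R(S,t)\le\Delta(S),\tag{19}$$
$$\Delta(S)\le(C')^{|S|}\sum_{e\in S}W_e,\tag{20}$$
$$\kappa_\ell\,\Delta(\Lambda_{2\ell})\le2\sum_{x\in Z_\ell}\Delta^+(x+\Lambda_\ell),\tag{21}$$
$$\mathbf E_{\Lambda_{2\ell},0}\,\Delta^+(\Lambda_\ell)\le\mathcal R(\Lambda_{2\ell},t)+(1-u_t^*(\ell))\,\Delta(\Lambda_{2\ell}).\tag{22}$$

Inequality (19) follows from $\mathcal R(S,t)=\mathbf E_{S,t}F-\mathbf E_{S,0}F$.

Let $\mathcal A$ be the union or the intersection of increasing events $\mathcal A_i$. Then $\sum_i1_{\mathcal A_i}-1_{\mathcal A}$ is increasing, so FKG gives
$$\operatorname{Cov}_\phi(\mathcal H,\mathcal A)\le\sum_i\operatorname{Cov}_\phi(\mathcal H,\mathcal A_i).\tag{23}$$
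Apply this to the events $\{e\text{ open}\}$, $e\in S$, whose covariances with $\mathcal H$ are comparable to $\partial_eF$. The events $\{S\text{ open}\}$ and $\{S\text{ closed}\}$ have probability at least $c^{|S|}$. This proves (20).

For (21), let $N=\bigcap_{x\in Z_\ell}N_x(k)$ and $N^*=\bigcap_{x\in Z_\ell}N^*_x(k)$. The event $N$ is determined by the open clusters of the boxes $x+\Lambda_k$. On $N$, these clusters do not reach the sides of the large square. Conditioning on them leaves the FK measure on the graph with these clusters deleted. This argument and its dual give
$$\phi(\mathcal H\mid N)\le\phi(\mathcal H\mid\Lambda_{2\ell}\text{ closed}),\qquad\phi(\mathcal H\mid N^*)\ge\phi(\mathcal H\mid\Lambda_{2\ell}\text{ open}).$$
Both $N$ and $N^*$ have probability at least $\kappa_\ell$, by (2) and FKG. Thus
$$\kappa_\ell\Delta(\Lambda_{2\ell})\le\operatorname{Cov}_\phi(\mathcal H,N^c)+\operatorname{Cov}_\phi(\mathcal H,N^*).$$
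Any event determined in $x+\Lambda_\ell$ has covariance at most $\Delta^+(x+\Lambda_\ell)$ with $\mathcal H$. So (23) proves (21).

For (22), put $F^1=\phi(\mathcal H\mid\Lambda_\ell\text{ open})$. The same conditioning gives $\phi(\mathcal H\mid N_0^*(\ell))\ge F^1$. Given the complementary event, $\mathcal H$ has probability at least $F^1-\Delta(\Lambda_{2\ell})$. Hence
$$F^1-F\le(1-e^{-2\Gamma_0^*(\ell)})\,\Delta(\Lambda_{2\ell}).$$
Apply $\mathbf E_{\Lambda_{2\ell},t}$. Since $F^1$ is increasing, $\mathbf E_{\Lambda_{2\ell},0}F^1\le\mathbf E_{\Lambda_{2\ell},t}F^1$, and (22) follows.

**Step 2: a stationary limit.** Suppose, for a contradiction, that $u^*_{M/L}(L)>1-\varepsilon_1$ for all $L$ in an infinite set $\mathcal L$.

Let $F_L$ be the crossing probability of Step 1 for the square $\Lambda_{3L}$. Proposition 7 and (3) give $\mathbf EF_L\le1-c$. The dual of (3), with (1), gives $\mathbf E_{M/L}F_L\ge1-C\varepsilon_1$ for $L\in\mathcal L$. We require $C\varepsilon_1\le c/2$.

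Put $V_L=L^{-1}\sum_e\nabla_eF_L$. By (11), $0\le V_L\le C'$. The mean value theorem gives $\mathbf E_\tau V_L\ge c'$ for some $\tau\le M/L$. By (17), $\|V_L\|_2\ge c'$, and therefore
$$\mathbf EV_L\ge c'\qquad(L\in\mathcal L).\tag{24}$$

For each $x\in\Lambda_{3L-\sqrt L}$, form the quantities $W_e$ and $\Delta^\pm(S)$ for the square $x+\Lambda_{3L}$. Sum them over $x$ and divide by $L$. For fixed $e$ and $S$, these normalized sums are defined for all large $L$.

By (11), (20) and Cauchy–Schwarz, any $p$ terms of such a normalized sum have total $L^2$ norm $O(\sqrt p/L)$. The implicit constant may depend on $S$. The sums are therefore bounded in $L^2$. Along a diagonal subsequence of $\mathcal L$, they all converge weakly. From now on, $W_e$ and $\Delta^\pm(S)$ denote these limits, and $\Delta,\mathcal R$ are defined from them as before.

The limits have three properties.

- The monotonicity and measurability statements of Step 1 still hold, as do (19)–(22). Indeed, these are linear conditions with bounded operators independent of the large square, so they survive sums and weak limits.
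- The limits are translation-covariant functions of the couplings. Indeed, shifting the range of $x$ by a fixed vector changes only $O(L)$ terms.
- For a horizontal edge $e_1$ and a vertical edge $e_2$, we have $\mathbf EW_{e_1}+\mathbf EW_{e_2}>0$. This follows from (24), since the $O(L^{3/2})$ omitted edges near the boundary contribute $O(L^{-1/4})$.

**Step 3: superlinear growth.** By the mean ergodic theorem, $\ell^{-2}\sum_{e\in\Lambda_\ell}W_e$ converges in $L^2$ to a constant $w>0$. By (17), for every fixed $b>0$,
$$\ell^{-1}\mathcal R(\Lambda_\ell,b/\ell)\longrightarrow bw\quad\text{in }L^1.\tag{25}$$
Since $b$ is arbitrary, (19) implies
$$\Delta(\Lambda_\ell)/\ell\longrightarrow\infty\quad\text{in probability}.\tag{26}$$

**Step 4: doubling of a fractional moment.** By (16), $\mathbf P(\kappa_\ell<\eta)\le C_0\eta^\alpha$, where we may take $C_0\ge1$ and $0<\alpha\le1$. Set $s=\alpha/8$ and
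$$D(\ell)=\mathbf E\Delta(\Lambda_\ell)^s,\qquad D^+(\ell)=\mathbf E\Delta^+(\Lambda_\ell)^s,\qquad q(\ell)=D(2\ell)/D(\ell).$$
For large $\ell$, (20) and (26) give $1\le q(\ell)\le e^{C'\ell^2}$.

The variable $\kappa_\ell$ depends only on the couplings in $\Lambda_{4\ell}$, so it is independent of $\Delta(\Lambda_{4\ell})$. Use (21) on $\{\kappa_\ell\ge\eta\}$, and use $\Delta(\Lambda_{2\ell})\le\Delta(\Lambda_{4\ell})$ on its complement. By stationarity,
$$D(2\ell)\le C\eta^{-s}D^+(\ell)+C_0\eta^\alpha D(4\ell).$$
Choose $\eta$ so that $C_0\eta^\alpha q(2\ell)=1/2$. This gives
$$D(2\ell)\le Cq(2\ell)^{1/8}D^+(\ell).$$
In particular, $\log q(\ell)\le C+\frac18\log q(2\ell)$. Iterate this inequality. Since $8^{-j}\log q(2^j\ell)\to0$, we obtain $q(\ell)\le C$. Hence, for all large $\ell$,
$$D(2\ell)\le C_1D^+(\ell),\tag{27}$$
where $C_1$ depends only on $\mathcal I$.

**Step 5: the contradiction.** For large $\ell\in\mathcal L$, take $t=M/\ell$ in (22). Jensen's inequality and (25) give
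$$D^+(\ell)\le(C'\ell)^s+\varepsilon_1^sD(2\ell).$$
Our second and last requirement on $\varepsilon_1$ is $C_1\varepsilon_1^s\le1/2$. Then (27) gives $D(2\ell)\le C'\ell^s$ along $\mathcal L$. This contradicts (26). ∎

We now convert the tilt into a change of temperature. Choose $\mathcal I$ to contain all couplings for $\beta\in[\beta_0/2,2\beta_0]$.

**Corollary 9.** In the setting of Theorem 1, there is $c>0$ such that, for every $M$ and all sufficiently large $n$,
$$u(\ell),u^*(\ell)\ge c\qquad\text{whenever }\ell\le n\text{ and }|\beta-\beta_0|\le M/n.$$

*Proof.* Tilt the law of $J$ by $1+t(J-\mathbf EJ)$. Let $U(\beta,t)$ be either $u^*(\ell)$ or $1-u(\ell)$. By (10) and (18), $0\le\partial_\beta U\le C'\partial_tU$, uniformly in $\ell$. For small $y>0$, it follows that
$$U(\beta_0,-C'y)\le U(\beta_0-y,0)\le U(\beta_0+y,0)\le U(\beta_0,C'y).$$

Put $\varepsilon=\min(\varepsilon_0,\varepsilon_1)/2$, and let $C$ be the corresponding constant of Proposition 7. If $\ell\le Cn$, then $|\beta-\beta_0|\le CM/\ell$. Proposition 8 and its dual give $u(\ell),u^*(\ell)\le1-\varepsilon$ once $\ell$ exceeds a threshold independent of $n$. For the finitely many smaller $\ell$, the same bound holds for large $n$ by Lemma 5 and continuity. Apply Proposition 7. ∎

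## 6. From positive probability to high probability

We need a version of the Falik–Samorodnitsky inequality [FS] for arbitrary laws on $\mathcal I$.

**Lemma 10.** Let $F$ be a $C^1$ function of finitely many independent couplings in $\mathcal I$, with variance $v>0$. Then
$$v\log\frac{v}{C\sum_e(\mathbf Ed_eF)^2}\le C\sum_e\mathbf E(d_eF)^2.$$

*Proof.* Order the edges, and let $V_i$ be the martingale increments of $F$ for the resulting filtration $(\mathcal F_i)$. Then $\sum_i\mathbf EV_i^2=v$ and $\mathbf E|V_i|\le C\mathbf Ed_iF$. Write $\operatorname{Ent}(Z)=\mathbf E[Z\log(Z/\mathbf EZ)]$. Jensen's inequality and the log-sum inequality give
$$\sum_i\operatorname{Ent}(V_i^2)\ge\sum_i\mathbf EV_i^2\log\frac{\mathbf EV_i^2}{(\mathbf E|V_i|)^2}\ge v\log\frac v{\sum_i(\mathbf E|V_i|)^2}.$$

For a function $V$ of one coupling, put $\bar V=V-\mathbf EV$. Rothaus's inequality [BGL, Lemma 5.1.4] states that $\operatorname{Ent}(V^2)\le\operatorname{Ent}(\bar V^2)+2\mathbf E\bar V^2$. Hence
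$$\operatorname{Ent}(V^2)\le3\|\bar V\|_\infty^2\le C\int_{\mathcal I}V'(y)^2\,dy.$$
By tensorization of entropy,
$$\sum_i\operatorname{Ent}(V_i^2)\le C\sum_e\int_{\mathcal I}\sum_i\mathbf E\big(\partial_eV_i|_{K_e=y}\big)^2\,dy.$$
Fix $e$ and $y$, and put $Z=\partial_eF|_{K_e=y}$. The function $\partial_eV_i|_{K_e=y}$ is zero for $i<e$, equals $\mathbf E[Z\mid\mathcal F_e]$ for $i=e$, and is the $i$-th martingale increment of $Z$ for $i>e$. So the inner sum equals $\mathbf EZ^2\le\mathbf E(d_eF)^2$. ∎

**Proof of Theorem 1(a).** We average over translations, as in [BKS]. Let $F'$ be the value of $m$ between the short sides of $[-\ell,5\ell]\times[0,\lfloor\ell/2\rfloor]$. Let $F$ be the average of its translates by the lattice points of $[0,\ell/4]^2$. Monotonicity gives $0\le F\le m_\ell$.

By (11), convexity and Cauchy–Schwarz,
$$\sum_e(d_eF)^2\le C,\qquad\max_e\mathbf Ed_eF\le\frac C{\ell^2}\sum_e\mathbf Ed_eF'\le\frac C\ell.\tag{28}$$

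Fix a large number $B$. For all sufficiently large $\ell$, Corollary 9 and the dual of (3) give
$$\mathbf EF\ge c_0\qquad\text{for all }\beta\in[\beta_0-2B/\ell,\ \beta_0-B/\ell].$$
The constant $c_0>0$ does not depend on $B$.

Since $0\le F\le1$, some $\beta_1$ in this interval satisfies $\frac d{d\beta}\mathbf EF\le\ell/B$. At $\beta_1$, (10) gives $\sum_e\mathbf Ed_eF\le C'\ell/B$, with $C'$ independent of $B$ and $\ell$. Together with (28), this yields
$$\sum_e(\mathbf Ed_eF)^2\le C'/B.$$
Lemma 10 now gives $\operatorname{Var}F\le C'/\log B$ at $\beta_1$. By Chebyshev's inequality and monotonicity in $\beta$,
$$\mathbf P(m_\ell<c_0/2)\le C'/\log B\qquad\text{for all }\beta\ge\beta_0-B/\ell.$$

Take $\ell=\lfloor n/20\rfloor$. For $B\ge M$, this range contains $|\beta-\beta_0|\le M/n$. Letting $n\to\infty$ and then $B\to\infty$ shows that $m_\ell\ge c_0/2$ with probability tending to one, uniformly in this window.

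The same argument on the dual lattice, using the interval $[\beta_0+B/\ell,\beta_0+2B/\ell]$, applies to $m_\ell^*$. A union bound in (5) completes the proof. ∎
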